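\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Sh}{\mathfrak{Sh}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\SSu}{\mathrm{SS}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Flexibility from Floer homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Weinstein structure on $\bR^{2n}$. This determines a category of microlocal sheaves of spectra, the sheaf-theoretic model for the wrapped Fukaya category of $X$ over the sphere spectrum. We prove that:

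(a) this category vanishes if and only if $X\times(\bC^*)^k$ is symplectomorphic to $\bC^n\times(\bC^*)^k$ for large $k$;

(b) for an arbitrary stably framed Weinstein manifold, it vanishes if and only if the manifold stably embeds in a subcritical one.

Thus Floer homotopy theory is a complete obstruction to stable symplectic flexibility of the ball. The key ingredient is a converse to Tamarkin's non-displaceability theorem, in which a nullhomotopy of a class in stable cohomotopy is converted into a Hamiltonian isotopy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Weinstein manifolds of dimension at least six come in two kinds. The flexible ones are classified by homotopy theory \cite{CE,Murphy}. The others are abundant, even on Euclidean space \cite{SS,McLean}, and are usually recognised by a Floer-theoretic invariant that would vanish if they were flexible. A basic problem is to decide whether there is any further obstruction: \emph{if its Floer theory vanishes, is a Weinstein manifold flexible?}

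The answer depends on what is meant by Floer theory. Murphy and Siegel \cite{MS} found non-flexible domains with vanishing symplectic cohomology, which they detected by twisting the coefficients. Floer homotopy theory supplies a much larger stock of coefficients, the universal one being the sphere spectrum $\bS$. Porcelli and Smith \cite{PS} determined what this adds for isomorphisms between compact exact Lagrangians, and deduced constraints on bordism classes and smooth structures. Lazarev, Sylvan and Tanaka \cite{LST} proposed studying Weinstein sectors up to stabilisation by cotangent bundles, an operation under which the spectral Fukaya category should be unchanged.

In all of this work Floer theory serves as an obstruction. This paper goes in the opposite direction. We show that over $\bS$ the vanishing of the invariant \emph{produces} Hamiltonian isotopies and symplectomorphisms, once one stabilises.

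\subsection{Results}

Weinstein manifolds are complete and of finite type, and $\fc_X$ denotes the core of $X$. To a stably polarised Weinstein manifold and a commutative ring spectrum $R$, Nadler and Shende \cite{NS} associate a stable category $\Sh(X;R)$ of microlocal sheaves on $\fc_X$. For $R=\bZ$ its compact objects recover the wrapped Fukaya category \cite{GPS}. We take $\Sh(X;\bS)$ as our model for the spectral wrapped Fukaya category; no comparison with a model built from flow categories is needed.

A \emph{Weinstein ball} is the completion of a Weinstein domain diffeomorphic to $B^{2n}$, with $n\geq1$. Its stable polarisation is unique up to homotopy.

\begin{thm}\label{thm:main}
Let $X^{2n}$ be a Weinstein ball. The following are equivalent.
\begin{enumerate}
\item $\Sh(X;\bS)=0$.
\item $X\times T^*S^1\times Y$ is Liouville isomorphic to $\bC^n\times T^*S^1\times Y$, for every Weinstein manifold $Y$ of sufficiently large dimension.
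\item $X\times T^*B$ is symplectomorphic to $\bC^n\times T^*B$, for some closed manifold $B$.
\item $\fc_X\times T^k$ is Hamiltonian displaceable in $X\times T^*T^k$, for some $k$.
\end{enumerate}
\end{thm}

We call such an $X$ \emph{stably standard}. Taking $Y$ to be the cotangent bundle of a torus, this is equivalent to asking that $X\times(\bC^*)^k\cong\bC^n\times(\bC^*)^k$ for all large $k$.

When $X$ has cohomology, the examples of \cite{MS} show that one should not expect a single choice of coefficients to detect flexibility. There is nonetheless a geometric characterisation of vanishing. A \emph{stable framing} is a stable complex trivialisation of $TX$; it determines a stable polarisation.

\begin{thm}\label{thm:framed}
Let $X^{2n}$ be the completion of a stably framed Weinstein domain $X_0$. Then $\Sh(X;\bS)=0$ if and only if, for some $l$, there is an exact symplectic embedding
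\[
X_0\times D^*S^l\times D^*S^1\longrightarrow \bC^{n+l}\times T^*S^1
\]
compatible with the stable polarisations.
\end{thm}

Both theorems come from a general mechanism for displacing closed sets. Its simplest form involves no Weinstein structure. For $C\subset T^*N$, write
\[
\widehat C=\{\tau(da-p\,dx)\ :\ \tau\geq0,\ (x,p)\in C,\ a\in\bR\}\subset T^*(N\times\bR_a).
\]

\begin{thm}\label{thm:tamarkin}
Let $N$ be a closed manifold and $C\subset T^*N$ any compact subset. Suppose that there is no $k$ for which $C\times T^k$ can be Hamiltonian displaced from the zero-section of $T^*(N\times T^k)$. Then there is a sheaf of spectra $F$ on $N\times\bR$, microsupported in $\widehat C$, with a global section whose restriction to $N\times\{a\}$ is zero for $a<0$ and non-zero for $a>0$.
\end{thm}

A sheaf with such a section is the obstruction used in Tamarkin's proof of non-displaceability \cite{Tamarkin,GS}. Theorem \ref{thm:tamarkin} says that over $\bS$ this method never misses. In the language of \cite{EP}, a set which is stably non-displaceable from the zero-section is heavy for stable cohomotopy.

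\begin{rmk}
The new content of all three theorems is the passage from algebra to geometry; the implication (3)$\Rightarrow$(1) and its analogue in Theorem \ref{thm:framed} follow quickly from \cite{NS}. We make no claim about unstabilised manifolds, and our bound on the dimension of $Y$ depends on $X$.
\end{rmk}

\subsection{Methods of proof}

Flow the zero-section of $T^*N$ by a non-negative Hamiltonian which vanishes on $C$, and let $f$ be a generating function for the result. There is a unit class in the stable cohomotopy of each sublevel set of $f$. If this class survives at every positive level, for every Hamiltonian, a limiting argument gives a sheaf microsupported on $C$ (Section \ref{sec:sheaves}).

Suppose instead that it dies at a positive level. A class in cohomotopy is a map to a sphere, so we obtain an actual nullhomotopy. We insert this into a quadratic form, and get a function which is fibrewise diffeomorphic to that form but lies strictly below $f$ (Section \ref{sec:gf}). This closes up the original isotopy to a loop of functions which increases along $C$. The graph of the differential of the loop is the required displacement. It is at this step that the sphere spectrum is used: the vanishing of a cohomology class would not supply a map.

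To treat a Weinstein manifold, we realise $X\times\bC^3$ inside a cotangent bundle and apply the same argument to the diagonal. This displaces $\fc_X\times\bR^3$ from $\fc_X\times i\bR^3$, stably. Two transverse planes are the local model for a crossing change of Legendrians. Hence in a product with $X$ the attaching spheres of the second factor can be passed through themselves, and so made loose (Section \ref{sec:flex}).

Several of the ideas have precedents. Eliashberg and Gromov \cite{EG} used stable Morse theory of generating functions to remove Lagrangian intersections. Courte and Shende \cite{CS} have recently given a topological classification of generating functions. Displacement by suspending a loop with non-vanishing Hamiltonian goes back to Polterovich \cite{Polterovich}. Our limiting sheaf is a variant of the wrappings of Kuo \cite{Kuo}. Removing the double points of a product by displacing one factor is a classical device, cf.\ \cite{ALP}. We believe that Proposition \ref{prop:loop}, on which everything rests, is new.

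\subsection{Sample applications}

Theorem \ref{thm:main} has consequences which do not mention Floer theory. For instance, by (3)$\Rightarrow$(2), if one cotangent bundle $T^*B$ makes $X$ standard, then so does $T^*(S^1\times B')$ for \emph{every} closed $B'$ of large dimension. In a different direction, the nilpotence theorem lets us replace $\bS$ by a complex oriented theory.

\begin{cor}\label{cor:MU}
A Weinstein ball $X$ is stably standard if and only if $\Sh(X;MU)=0$.
\end{cor}

When ordinary Floer theory vanishes, the remaining obstruction is a finite list of Morava $K$-theory groups; see Corollary \ref{cor:morava}.

\section{Applications}

We deduce these consequences from Theorem \ref{thm:main} and Lemma \ref{lem:model} below. Let $X$ be a Weinstein ball and $\Lambda\subset S^*\bR^N$ the subanalytic isotropic set provided by that lemma. Compactly supported sheaves of spectra microsupported at infinity in $\Lambda$ are constructible for a fixed finite triangulation of a ball, and are closed under limits and colimits. They therefore form a category with a single compact generator. Let $E_X$ be its endomorphism ring spectrum. Sheaves of $R$-modules with the same microsupport condition are $R\wedge E_X$-modules, so Lemma \ref{lem:model}(4) gives
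\begin{equation}\label{eq:ring}
\Sh(X;R)=0\quad\Longleftrightarrow\quad R\wedge E_X=0.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:MU}]
For a ring spectrum $E$, the kernel of $\pi_*E\to MU_*E$ consists of nilpotent elements \cite{DHS}. Applying this to the unit, $MU\wedge E_X=0$ if and only if $E_X=0$. Now use \eqref{eq:ring} and Theorem \ref{thm:main}.
\end{proof}

Write $K(p,h)$ for Morava $K$-theory at the prime $p$ and height $h$.

\begin{cor}\label{cor:morava}
Let $X$ be a Weinstein ball with $SH^*(X;\bZ)=0$. Then $K(p,h)_*E_X=0$ for all but finitely many pairs $(p,h)$ with $1\leq h<\infty$, and $X$ is stably standard if and only if it vanishes for all of them.
\end{cor}

\begin{proof}
Wrapped Floer cohomology groups are unital modules over $SH^*(X;\bZ)$, so $\Sh(X;\bZ)=0$ by \cite[Theorem 1.4]{GPS}. Hence $H\bZ\wedge E_X=0$. The unit of $E_X$ therefore factors through a map $\bS\to E'$ to a finite spectrum which is zero on homology. Once $2p^h-2$ is large compared with the dimensions of the cells of $E'$, this map is also zero on $K(p,h)$-homology, and so $K(p,h)\wedge E_X=0$. Finally, a ring spectrum is zero if it is acyclic for all $K(p,h)$ with $0\leq h\leq\infty$ \cite{HS}. The cases $h=0,\infty$ are ordinary homology.
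\end{proof}

\section{Microlocal category recap}

\subsection{Sheaves}

Sheaves take values in spectra, or in $R$-modules where indicated, and $\SSu(F)$ is the microsupport. We use the following facts from \cite{KS}, which hold with these coefficients, cf.\ \cite{JT,NS}.

\begin{enumerate}
\item[(S1)] Sheaves microsupported in a given closed conic set are closed under limits and colimits. A sheaf is locally constant if and only if it is microsupported in the zero-section.
\item[(S2)] If $\pi:M\times M'\to M$ is proper on the support of $F$, every covector in $\SSu(\pi_*F)$ is the first component of a covector $(\xi,0)\in\SSu(F)$.
\item[(S3)] If $\SSu(F)\subset A\times T^*M'$, with $A\subset T^*M$ closed and conic, then the restriction of $F$ to each slice $M\times\{y\}$ is microsupported in $A$.
\end{enumerate}
The last two are cases of \cite[5.4.4 and 6.4.4]{KS}. For compact $\Lambda\subset S^*\bR^N$, let $\sh_\Lambda(R)$ be the category of compactly supported sheaves of $R$-modules on $\bR^N$ whose microsupport at infinity lies in $\Lambda$.

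\subsection{Weinstein manifolds}

We allow Morse--Bott Weinstein structures. Cores are taken to be Whitney stratified, and subanalytic when needed; this is achieved by a small perturbation \cite{GPS}. The \emph{relative core} of $(W,\lambda)$ and $\Lambda\subset\partial_\infty W$ is the union of the core and the Liouville cone on $\Lambda$. Given a stable polarisation, $\Sh_\Lambda(W,\lambda;R)$ is the category of microsheaves supported on it. We need the following from \cite{NS}.

\begin{enumerate}
\item[(M1)] If $\lambda'-\lambda$ is the differential of a compactly supported function, and both relative cores are Whitney stratified and isotropic, there is a fully faithful functor $\Sh_\Lambda(W,\lambda;R)\to\Sh_\Lambda(W,\lambda';R)$.
\item[(M2)] An exact codimension zero embedding of a Weinstein domain $W_0$ in a Weinstein manifold $W$, compatible with stable polarisations, gives a fully faithful functor $\Sh(W_0;R)\to\Sh(W;R)$.
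\item[(M3)] Microsheaves on a cotangent bundle, with its fibre polarisation, are sheaves. Microsheaves on $\fc_X\times B\subset X\times T^*B$ are local systems on $B$ valued in $\Sh(X;R)$. Microsheaves on a set are unaffected by adding to $\lambda$ the differential of a function vanishing on that set.
\item[(M4)] The support of a microsheaf is coisotropic. In particular it is nowhere locally contained in a subcritical isotropic submanifold.
\end{enumerate}
Here (M1) is \cite[Theorem 1.3(2) and Remark 1.4]{NS}. Statement (M2) is the gapped specialisation of \cite[Section 9]{NS}, applied to the core of $W_0$; see also \cite{Li}. The other two are basic properties of the construction.

From \cite{CE} we use the $h$-principle for subcritical isotropic embeddings, and the uniqueness theorem \cite[Theorem 14.5]{CE}. The latter says that in dimension at least six, two flexible Weinstein structures on a domain are Weinstein homotopic if their symplectic forms are homotopic through non-degenerate forms. Their completions are then Liouville isomorphic.

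\subsection{A model in a cotangent bundle}

A closed subset of $T^*\bR^N$ is \emph{conical with end $\Lambda\subset S^*\bR^N$} if its projection to $\bR^N$ is bounded, and outside a compact set it agrees with the fibrewise cone $\bR_{>0}\Lambda$. Let
\[
\Xi=\{\zeta x:\zeta\in\bC,\ x\in\bR^3\}\subset\bC^3.
\]
This is a four-dimensional cone containing $\bR^3$ and $i\bR^3$.

\begin{lem}\label{lem:model}
Let $X^{2n}$ be stably framed, with core $\fc$, and put $N=n+3$. There are a Weinstein manifold $V$, obtained from $X\times\bC^3$ by attaching subcritical handles, and a symplectomorphism $\Phi:V\to T^*\bR^N$, with the following properties.
\begin{enumerate}
\item The framing of $X$ extends over $V$. If $X$ is a ball, then $V=X\times\bC^3$.
\item The set $\fc\times(\Xi\setminus0)$ is disjoint from the core of $V$.
\item $\Phi(\fc\times\bR^3)$ and $\Phi(\fc\times i\bR^3)$ are conical, with disjoint subanalytic ends $\Lambda$ and $\Lambda'$.
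\item For every $R$, we have $\Sh(X;R)=0$ if and only if $\sh_\Lambda(R)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $X$ has the homotopy type of an $n$-complex, it can be made contractible by attaching cells of dimension at most $n+1$. As $n+1<N$, the subcritical $h$-principle lets us attach corresponding Weinstein handles to $X\times\bC^3$, with normal framings chosen so that the complex trivialisation extends. The attaching spheres have dimension at most $n$. The link of $\fc\times\Xi$ has dimension at most $n+3$, in a contact manifold of dimension $2n+5$, so generically they miss it. This gives (1) and (2). We view $X\times\bC^3$ as an open subset of $V$ using the Liouville flow.

The manifold $V$ is subcritical and contractible. By the $h$-cobordism theorem and the uniqueness theorem, it is Liouville isomorphic to $\bC^N$. Let $D\subset\bR^N$ be a closed ball. Choose a vector field $\xi$ on $\bR^N$ which vanishes on $D$, points radially outwards elsewhere, equals $x/2$ far out, and has derivative of norm less than $1$. The sum of $p\,\partial_p$ and the cotangent lift of $\xi$ is a Liouville field on $T^*\bR^N$ with core $D$. Deforming $\xi$ linearly to $x/2$ shows that its Liouville form $\lambda'$ is homotopic to the radial one. So there is a Liouville isomorphism $\Phi:V\to(T^*\bR^N,\lambda')$.

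Any proper compact subset of the standard contact sphere can be isotoped into a given open set. We may therefore assume that the ends $\Lambda,\Lambda'$ of $\fc\times\bR^3$ and $\fc\times i\bR^3$ lie in $S^*(\operatorname{int}D)$, where $\lambda'$ is the canonical form. After analytic approximation of the contactomorphism at infinity, they are subanalytic. This gives (3).

The relative core of $(V,\Lambda)$ is the union of $\fc\times\bR^3$ and subcritical cells. By (M3) and (M4), its category of microsheaves is $\Sh(X;R)$. The relative core of $(T^*\bR^N,\lambda',\Lambda)$ is $D\cup\bR_{>0}\Lambda$, and by (M3) its category is $\sh_\Lambda(R)$. The polarisations agree because $V$ is contractible. Now apply (M1) in both directions.
\end{proof}

\section{Generating functions}\label{sec:gf}

\subsection{Stable displacement}

\begin{defn}
Let $A,B$ be closed subsets of a symplectic manifold $W$. We say that $A$ is \emph{$(k,m)$-displaceable} from $B$ if some compactly supported Hamiltonian isotopy of $W\times T^*T^k\times\bC^m$ makes $A\times T^k\times\bR^m$ disjoint from $B\times T^k\times i\bR^m$.
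\end{defn}

Any pair of transverse Lagrangian planes in $\bC^m$ could be used here, so the relation is symmetric. It also persists when $m$ is increased. To see this, multiply the Hamiltonian by $\chi(w/R)$, where $w$ is the new complex coordinate and $\chi$ is a bump function equal to $1$ on the unit disc. Points with $|w|<R$ move as before. The others have $w$ changed by $O(1/R)$, so for large $R$ they cannot get from $\bR$ to $i\bR$.

\begin{lem}\label{lem:tori}
If $A,B$ are compact and $A$ is $(k,m)$-displaceable from $B$, then $A\times T^{k+m}$ is Hamiltonian displaceable from $B\times T^{k+m}$ in $W\times T^*T^{k+m}$.
\end{lem}

\begin{proof}
Move the zero-section of $T^*T^m$ to the graph of $\kappa\,d\mu$, with $\mu$ a Morse function. The two Lagrangians meet transversely, and near each intersection point there is a Darboux ball in which they are $\bR^m$ and $i\bR^m$. Fibrewise scaling shows that these disjoint balls can be made arbitrarily large by increasing $\kappa$. Perform the given isotopy in each of them.
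\end{proof}

\subsection{The unit class}\label{sec:unit}

Let $N$ be a closed manifold, and let $H\geq0$ be a Hamiltonian on $T^*N$ whose flow is defined on the zero-section for time $T$. The resulting Lagrangians have generating functions \cite{Chekanov,EG}. That is, there is a smooth family
\[
f_s:N\times E\longrightarrow\bR,\qquad s\in[0,T],\qquad E=E^+\oplus E^-,
\]
with $E^\pm$ Euclidean spaces, which has the following properties.
\begin{itemize}
\item $f_0=q:=|v^+|^2-|v^-|^2$, and $f_s=q$ outside a compact set.
\item The points $(x,\partial_xf_s)$, taken over the locus $\partial_vf_s=0$, sweep out the image of the zero-section at time $s$.
\item On that locus, $\partial_sf_s=H(x,\partial_xf_s)$.
\end{itemize}
The last property fixes our sign convention for Hamiltonian flows. After stabilising we may assume that
\begin{equation}\label{eq:range}
i:=\dim E^-\geq\dim N+\dim E^++4.
\end{equation}

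Put $f=f_T$. The projection $v^-:\{f\leq a\}\to E^-$ is proper. It therefore defines a class in compactly supported stable cohomotopy,
\[
u(a)\in\pi^i_c(\{f\leq a\}),
\]
which we call the \emph{unit}. These classes are compatible with restriction to lower levels.

The following is the usual monotonicity of spectral invariants \cite{Viterbo}.

\begin{lem}\label{lem:monotone}
$u(a)=0$ for $a<0$.
\end{lem}

\begin{proof}
Choose $\eta>0$ with $a+\eta T<0$. At a critical point of $f_s$ on $N\times E$ we have $-\partial_sf_s\leq0$. By a partition of unity, there is a vector field $-\partial_s+Y$ on $[0,T]\times N\times E$, with $Y$ compactly supported and tangent to $N\times E$, along which $f_s$ has derivative less than $\eta$. Its flow gives a compactly supported isotopy of $N\times E$ carrying $\{f\leq a\}$ into $\{q\leq a+\eta T\}$. On the latter set $v^-$ is nowhere zero, so its class vanishes.
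\end{proof}

\subsection{Closing the loop}

\begin{prop}\label{prop:loop}
Suppose that $H$ vanishes on a closed set $C\subset T^*N$, and that $u(\varepsilon)=0$ for some $\varepsilon>0$. Then there are a non-degenerate quadratic form $Q^+$ on some $\bR^m$, and a compactly supported function $P$ on $N\times S^1\times\bR^m$, such that the graph of $d(Q^++P)$ is disjoint from
\[
C\times S^1\times\bR^m\subset T^*N\times T^*S^1\times T^*\bR^m.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the nullhomotopy.} Decreasing $\varepsilon$, assume that it is a regular value of $f$. Let $Z=\{f\leq\varepsilon\}$, and let $Z_\infty\subset Z$ be the collar where $|v^-|$ exceeds a large constant. Then $\pi^i_c(Z)=\pi^i(Z,Z_\infty)$, and $u(\varepsilon)$ is the coboundary of the class of
\[
v^-/|v^-|:Z_\infty\longrightarrow S^{i-1}.
\]
Since $u(\varepsilon)=0$, this class extends stably over $Z$. By \eqref{eq:range} we have $\dim Z\leq2(i-1)-2$, so by Freudenthal's theorem the map itself extends. Extending further over $N\times E$ and smoothing, we obtain
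\[
g:N\times E\longrightarrow E^-,
\]
nowhere zero on $Z$, such that $h:=g-v^-$ has compact support.

\emph{Step 2: a quadratic form below $f$.} We claim that there are $K\geq8$ and $0<\delta\leq\frac12$ with
\begin{equation}\label{eq:ineq}
f+\tfrac K2|g|^2-\delta|v|^2>\tfrac\varepsilon2\quad\text{on }N\times E.
\end{equation}
Choose $R_0$ with $R_0^2>\varepsilon$, such that $f=q$ and $g=v^-$ for $|v|\geq R_0$. There the left side is at least $\frac12|v|^2$, for all such $K$ and $\delta$. Next choose $\delta$ with $\delta R_0^2<\varepsilon/2$. This deals with the points outside $Z$ with $|v|\leq R_0$. On the remaining compact set $|g|$ is bounded away from zero, and we take $K$ large.

Introduce a variable $e\in E^-$, write $w=(v,e)\in\bR^m$, and set
\[
Q^+=q(v)+K|e|^2,\qquad Q^-=\delta|v|^2-K|e+v^-|^2.
\]
Both forms are non-degenerate of index $i$. Since $|e|^2+|e+v^-|^2\geq\frac13(|e|^2+|v^-|^2)$, the difference $Q^+-Q^-$ is positive definite. Each convex combination
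\[
Q_b=(1-b)Q^-+bQ^+
\]
is therefore positive on $\{e+v^-=0\}$ and negative on $\{e=0,\ v^+=0\}$. These subspaces have complementary dimensions, so $Q_b$ is non-degenerate.

Let $\chi:E^-\to[0,1]$ be a bump function equal to $1$ on the unit ball. For $R$ large, the formula
\[
\Theta_r(x,v,e)=\big(x,\ v,\ e+r\chi(e/R)\,h(x,v)\big),\qquad r\in[0,1],
\]
defines a compactly supported fibrewise isotopy of $N\times\bR^m$. Put $f_s^+=f_s+K|e|^2$. We claim that, for $R$ large,
\begin{equation}\label{eq:below}
f_T^+-Q^-\circ\Theta_1>\tfrac\varepsilon2\quad\text{everywhere.}
\end{equation}
If $|e|\leq R$ or $h(x,v)=0$, the left side equals $f+K|e|^2+K|e+g|^2-\delta|v|^2$. Then \eqref{eq:below} follows from \eqref{eq:ineq}, because $|e|^2+|e+g|^2\geq\frac12|g|^2$. Otherwise $(x,v)$ lies in the compact support of $h$, and the term $K|e|^2\geq KR^2$ dominates.

\emph{Step 3: the loop.} Let $G_\theta$, $\theta\in S^1=\bR/\bZ$, be the loop of functions on $N\times\bR^m$ obtained by concatenating the following four paths, each reparametrised to be stationary near its ends:
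\begin{enumerate}
\item[(i)] the straight line from $Q^-\circ\Theta_1$ to $f_T^+$;
\item[(ii)] the path $f_s^+$, run backwards from $f_T^+$ to $f_0^+=Q^+$;
\item[(iii)] the straight line from $Q^+$ to $Q^-$;
\item[(iv)] the path $Q^-\circ\Theta_r$, from $Q^-$ to $Q^-\circ\Theta_1$.
\end{enumerate}
Call $(x,w)$ a \emph{$C$-point} of $G_\theta$ if $\partial_wG_\theta=0$ and $(x,\partial_xG_\theta)\in C$ there. During (ii), $\partial_\theta G=0$ at every $C$-point, because $H$ vanishes on $C$. The same holds during (iii) and (iv), where each fibre has a single critical point, which is non-degenerate with value zero. During (i), inequality \eqref{eq:below} gives $\partial_\theta G\geq\frac\varepsilon2\sigma(\theta)$ at all points. Here $\sigma\geq0$ is the speed at which the line is traversed. Extend $\sigma$ by zero to the circle, so that $\int\sigma=1$.

There is thus a function $\beta$ on $S^1$ with $\beta'=\frac\varepsilon2(1-\sigma)$. At every $C$-point,
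\[
\partial_\theta(G+\beta)\geq\tfrac\varepsilon2>0.
\]
So the graph of $d(G+\beta)$ misses $C\times S^1\times\bR^m$.

\emph{Step 4: cutting off.} By construction $G+\beta=Q_{b(\theta)}+P_0$, where $b(\theta)\in[0,1]$, and $P_0$ and $\partial_wP_0$ are bounded. Let $\rho:\bR^m\to[0,1]$ be compactly supported, equal to $1$ for $|w|\leq R_1$, and with $|\nabla\rho|\leq\eta/|w|$. Such a $\rho$ exists for all $R_1,\eta>0$. Set $P=\rho\,(G+\beta-Q^+)$. Then
\[
\partial_w(Q^++P)=\big((1-\rho)\nabla Q^++\rho\nabla Q_{b(\theta)}\big)+\rho\,\partial_wP_0+(G+\beta-Q^+)\nabla\rho.
\]
The first term is the gradient of one of the forms $Q_b$, so has norm at least $c|w|$ for a fixed $c>0$. The second is bounded, and the third is $O(\eta|w|)$ for $|w|\geq1$. For $R_1$ large and $\eta$ small, $\partial_w(Q^++P)$ has no zero with $|w|\geq R_1$. For $|w|\leq R_1$ we have $Q^++P=G+\beta$, and Step 3 applies.
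\end{proof}

The graphs of $d(Q^++tP)$, $t\in[0,1]$, form a compactly supported Hamiltonian isotopy, and the graph of $dQ^+$ is a Lagrangian plane transverse to $\bR^m$. So the conclusion says that the zero-section is $(1,m)$-displaceable from $C$.

\section{Sheaves from non-displaceability}\label{sec:sheaves}

\subsection{A dichotomy}

\begin{prop}\label{prop:dichotomy}
Let $N$ be closed, and let $C_1\supset C_2\supset\cdots\supset C$ be closed subsets of $T^*N$. Suppose that for each $j$ there is a Hamiltonian $H_j\geq0$ with complete flow, which vanishes on $C$ and equals $1$ outside $C_j$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The conclusion of Proposition \ref{prop:loop} holds for $C$.
\item[(b)] There is a sheaf of spectra $F$ on $N\times\bR$, microsupported in the closure of $\widehat{C_j}$ for every $j$, with a global section whose restriction to $N\times\{a\}$ is zero for $a<0$ and non-zero for $a>0$.
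\end{enumerate}
\end{prop}

\begin{proof}
Apply Section \ref{sec:unit} to $H_j$, with $T=j$. We obtain a function $f$, an index $i$ and units $u_j(a)$. If some $u_j(a)$ with $a>0$ vanishes, then (a) holds. Assume that none does.

Let $F_j=\Sigma^i\pi_!\,\bS_{\{f\leq a\}}$, where $\pi:N\times E\times\bR\to N\times\bR$ is the projection. By base change,
\[
\pi_0\,\Gamma(N\times\{a\};F_j)=\pi^i_c(\{f\leq a\}).
\]
The proper map $\{f\leq a\}\to N\times E^-\times\bR$ gives a global section $u_j$ of $F_j$ which restricts to $u_j(a)$ for every $a$.

Over a bounded range of $a$, the region where $|v^-|$ is large is a collar and contributes nothing to $\pi_!$. Discarding it and applying (S2) gives the standard estimate: every non-zero covector in $\SSu(F_j)$ has the form
\[
\tau(da-\partial_xf\,dx),\qquad \tau>0,\quad\partial_vf=0,\quad a=f(x,v).
\]
Points outside $C_j$ are fixed by the flow of $H_j$. So a fibrewise critical point with $(x,\partial_xf)\notin C_j$ lies over the zero-section and has critical value $j$. Moreover, if $x$ is not in the projection of $C_j$, the function $f(x,\cdot)$ has no critical value below $j$, and the stalks of $F_j$ at $(x,a)$ vanish for $a<j$. Hence $F_j$ is microsupported in the closure of $\widehat{C_j}$ over the region $a<j$.

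Define
\[
F=\colim_{J\to\infty}\ \prod_{j\geq J}F_j,
\]
with the section $u$ induced by $(u_j)_j$. By (S1), $F$ has the required microsupport.

Let $a''<a'<0$. The sections of $F_j$ over $N\times[a'',a']$ agree with those over $N\times\{a'\}$, since the projection from $\{f\leq a,\ a''\leq a\leq a'\}$ to $\{f\leq a'\}$ is proper with intervals as fibres. By Lemma \ref{lem:monotone} every $u_j$ vanishes there. So $u$ vanishes on $N\times(a'',a')$.

Finally, suppose that $u$ vanishes on $N\times\{a\}$ for some $a>0$. Sections over a compact set commute with filtered colimits. So for some $J$, the section $(u_j)_{j\geq J}$ of the product vanishes on $N\times\{a\}$. Projecting to one factor gives $u_J(a)=0$, contrary to assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tamarkin}]
Take $C_j$ to be the closed $1/j$-neighbourhood of $C$. The sets $\widehat{C_j}$ are closed and intersect in $\widehat C$. Alternative (a) is excluded by Lemma \ref{lem:tori}, so (b) holds.
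\end{proof}

\subsection{Conical sets}

\begin{thm}\label{thm:conical}
Let $A',B'\subset T^*\bR^N$ be conical, with disjoint compact ends $\Lambda$ and $\Lambda'$. If $\sh_\Lambda(\bS)=0$, then $A'$ is $(1,m)$-displaceable from $B'$ for all large $m$.
\end{thm}

\begin{proof}
\emph{Step 1: reduction to cones.} Let $D\subset\bR^N$ be a closed ball containing the projections of $A'$ and $B'$. Put $A_0=D\cup\bR_{>0}\Lambda$ and $B_0=D\cup\bR_{>0}\Lambda'$.

Suppose that an isotopy $(1,m)$-displaces $A_0$ from $B_0$. Let $D_\delta=\{x\in D,\ |p|\leq\delta\}$. The intersections which remain when $A_0,B_0$ are replaced by $A_0\cup D_\delta$ and $B_0\cup D_\delta$ form a decreasing family of compact sets, with no common point. They are therefore empty for small $\delta$. A fibrewise scaling, which is conformally symplectic, carries $A'$ and $B'$ into these enlarged sets. So it suffices to treat $A_0$ and $B_0$. Since fibrewise negation is anti-symplectic, we may instead treat $A=-A_0$ and $B=-B_0$. As the ends are disjoint, $A$ and $B$ are a positive distance apart outside a compact set.

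\emph{Step 2: the diagonal.} Write $W=T^*\bR^N$, and $W^-$ for the same space with the opposite symplectic form. The linear symplectomorphism
\[
W\times W^-\longrightarrow T^*\bR^{2N},\qquad (x,p;\,x',p')\longmapsto(x,y;\,\xi,\eta)=(x,\,p';\ p-p',\,x'-x)
\]
takes the diagonal $\Delta$ to the zero-section. Let $C$ be the image of $A\times B$. Let $C_j$ be the image of the product of the closed $\delta_j$-neighbourhoods of $A$ and $B$, where $\delta_j$ decreases to $0$. If $\delta_1$ is small, there is $c>0$ such that
\begin{equation}\label{eq:gap}
|(\xi,\eta)|\geq c\quad\text{on $C_1$, over the complement of a compact subset of }\bR^{2N}.
\end{equation}
Choose $H_j\geq0$ with bounded gradient, vanishing on $C$ and equal to $1$ outside $C_j$. Its flow is complete.

Compactify $\bR^{2N}$ to $S^{2N}$. By \eqref{eq:gap}, the length in the round metric of covectors in $C_1$ tends to infinity as their base point tends to $\infty$. So $C$ and the $C_j$ are closed in $T^*S^{2N}$, and $H_j$ extends by $1$ near the fibre at $\infty$. We apply Proposition \ref{prop:dichotomy} on $S^{2N}$.

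Suppose that (b) holds. Over $\bR^{2N}$, use the coordinate $t=a+x\cdot y$ in place of $a$. Then
\[
\tau(da-\xi\,dx-\eta\,dy)=\tau(dt-p\,dx-x'\,dy).
\]
For a covector in $\widehat{C_j}$, the point $(x,p)$ lies within $\delta_j$ of $A$. Since $A$ is conic, the $T^*\bR^N_x$-component $(x,-\tau p)$ lies within $\delta_j(1+\tau)$ of $-A=A_0$. Letting $j\to\infty$, we find that over $\bR^{2N}$
\[
\SSu(F)\subset A_0\times T^*(\bR^N_y\times\bR_t).
\]
By (S3), the restriction of $F$ to each slice $\bR^N\times\{(y,t)\}$ lies in $\sh_\Lambda(\bS)$, so is zero. Thus $F$ is supported on $\{\infty\}\times\bR$. Over $\infty$, the closure of $\widehat{C_1}$ lies in $\{\tau=0\}$, again because the lengths of covectors tend to infinity. By (S1) and (S2), the pushforward of $F$ to $\bR$ is locally constant. It cannot then have a section which vanishes for $a<0$ but not for $a>0$.

So (a) holds, for some $Q^+$ and $P$. As $P$ is smooth on $S^{2N}$, it is bounded, and its Euclidean derivative in $(x,y)$ tends to zero at infinity. Multiply $P$ by a bump function in $(x,y)$ which varies slowly and far out. By \eqref{eq:gap} this creates no intersection with $C\times S^1\times\bR^m$. We conclude that $\Delta$ is $(1,m)$-displaceable from $A\times B$ in $W\times W^-$.

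\emph{Step 3: from the diagonal to $A$ and $B$.} In $W\times W^-\times W$, with coordinates $(z_1,z_2,z_3)$, consider the sets
\[
S_B=\{z_1\in B,\ z_2=z_3\},\qquad S_A=\{z_1=z_2,\ z_3\in A\}.
\]
Apply the isotopy of Step 2 in the variables $(z_3,z_2)$ and the stabilising variables, leaving $z_1$ fixed. This moves the stabilisation of $S_B$ off that of $S_A$, since a common point would have $(z_3,z_2)\in A\times B$.

To obtain compact support, multiply the Hamiltonian by a bump function of $z_1$. Take it equal to $1$ on an open ball containing all values of $z_2$ on the support of the Hamiltonian. A point which moves and ends in $S_A$ has $z_1$ in this ball at the end, hence throughout, so it follows the original flow. A point outside the support is fixed by both flows. Thus $S_B$ is $(1,m)$-displaceable from $S_A$.

The small diagonal $\{(z,z,z)\}$ is a symplectic subspace isomorphic to $W$. Its symplectic complement contains the transverse Lagrangian planes
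\[
\Pi=\{(0,z,z)\},\qquad\Pi'=\{(z,z,0)\}.
\]
In the resulting splitting $W\times\bC^{2N}$, we have $S_B=B\times\Pi$ and $S_A=A\times\Pi'$. Hence $B$ is $(1,m+2N)$-displaceable from $A$.
\end{proof}

Combining this with Lemma \ref{lem:model}, we obtain:

\begin{cor}\label{cor:cones}
If $X$ is stably framed and $\Sh(X;\bS)=0$, then $\fc\times\bR^3$ is $(1,m)$-displaceable from $\fc\times i\bR^3$ in $V$, for all large $m$.
\end{cor}

\section{Flexibility}\label{sec:flex}

\subsection{Products}

After a Weinstein homotopy, any Weinstein manifold $Y$ is obtained from a subcritical domain $Y_0$ by attaching critical handles along a Legendrian link $L\subset\Sigma=\partial Y_0$. We fix such a presentation.

\begin{lem}\label{lem:product}
If $L$ is a loose link, then $X\times Y$ is flexible for every Weinstein manifold $X$.
\end{lem}

\begin{proof}
Arrange that the critical points $a_i$ of middle index in $X$ lie on a single top level, and likewise for the points $b_j$ in $Y$. The critical points of middle index in $X\times Y$ are the $(a_i,b_j)$, and they lie on the top critical level. Choose disjoint neighbourhoods $U_i$ of the $a_i$, each meeting no stable manifold other than that of $a_i$.

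The Liouville flow identifies the sets $U_i\times\Sigma$, with contact form $\lambda_X+\alpha$, with disjoint open subsets of a level set just below the top level. Here $\alpha$ is the contact form on $\Sigma$. The attaching link meets $U_i\times\Sigma$ in $D_i\times L$, where $D_i$ is the stable disc of $a_i$.

Take $U_i$ to be a box in $T^*D_i$. Since $\lambda_X$ vanishes on $D_i$, we have $\lambda_X=\lambda_{\mathrm{can}}+dh$ with $h|_{D_i}=0$. Flowing in $\Sigma$ along the Reeb field for time $-h$ removes the term $dh$ and preserves $D_i\times L$. Multiplying $\lambda_X$ by a large constant makes the boxes as large as we like. By the definition of a loose chart \cite{Murphy}, the product of a loose chart with a sufficiently large box is a loose chart. The disjoint loose charts of $L$ thus give disjoint loose charts for all components of the attaching link.
\end{proof}

\subsection{Crossing changes}

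\begin{prop}\label{prop:crossing}
Let $X$ be a Weinstein manifold whose core is $(k,m)$-displaceable from itself, with $m\geq2$. For every Weinstein manifold $Y$ of dimension $2m+2$, the product $X\times T^*T^k\times Y$ is Liouville isomorphic to a flexible Weinstein manifold.
\end{prop}

\begin{proof}
Put $X'=X\times T^*T^k$, with core $\fc'$. The product $X'\times Y$ is obtained from $X'\times Y_0$ by attaching generalised handles $X'\times T^*D^{m+1}$. The attaching locus is a neighbourhood of $\fc'\times L$ in the Liouville hypersurface
\[
X'\times T^*L\subset X'\times\Sigma\subset\partial_\infty(X'\times Y_0).
\]
Up to Liouville isomorphism, the result depends only on the isotopy class of this hypersurface embedding, and the neighbourhood may be shrunk at will \cite{Avdek,Eliashberg}.

Each component of $L$ can be made loose by a stabilisation in a Darboux chart, in which one sheet of the front is pushed through another over a ball \cite[Sections 7.4 and 7.7]{CE}. This is a Legendrian regular homotopy $L_r$, $r\in[-1,1]$, which is embedded except for a single transverse crossing at $r=0$. We choose the contact form, and coordinates $B^{2m}\times\bR$ near the crossing, so that the form is $dz+\lambda_{\mathrm{rad}}$ and the two sheets are
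\[
i\bR^m\times\{0\}\qquad\text{and}\qquad\bR^m\times\{r\}.
\]
Correspondingly there is a family of hypersurface immersions of a neighbourhood of $\fc'\times L$. They are injective on $\fc'\times L$ except at $r=0$. We modify the family to remove this exception.

By hypothesis there is a compactly supported Hamiltonian isotopy $\psi_t$ of $X'\times\bC^m$, with $\psi_1(\fc'\times\bR^m)$ disjoint from $\fc'\times i\bR^m$. It lifts to strict contactomorphisms
\[
\tilde\psi_t(w,z)=(\psi_t(w),\,z+h_t(w))
\]
of $X'\times\bC^m\times\bR$, with $h_t$ zero outside the support of the isotopy. Conjugating by the Liouville flow preserves the two sets. So we may assume that the support projects into a small ball in $B^{2m}$, and that $|h_t|<\eta$ for a given small $\eta$.

Now proceed as follows.
\begin{enumerate}
\item[(i)] Follow $L_r$ up to $r=-2\eta$.
\item[(ii)] Apply $\tilde\psi_t$, $t\in[0,1]$, to the second sheet only. It remains in $\{z<-\eta\}$, so does not meet the first.
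\item[(iii)] Increase $r$ to $2\eta$, translating the modified sheet in the $z$-direction. The two sheets have disjoint projections to $X'\times\bC^m$, so again do not meet.
\item[(iv)] Undo $\tilde\psi_t$, in the region $\{z>\eta\}$, and follow $L_r$ to $r=1$.
\end{enumerate}
This is a compact family of Liouville hypersurface immersions, all injective on $\fc'\times L$. They are therefore embeddings on a fixed neighbourhood of $\fc'\times L$.

Repeating this for each component shows that $X'\times Y$ is Liouville isomorphic to $X'\times Y^\flat$, where $Y^\flat$ is built from $Y_0$ and a loose link. Now apply Lemma \ref{lem:product}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first observe that if $\fc_X$ is $(k,m)$-displaceable from itself, then
\begin{equation}\label{eq:standard}
X\times T^*T^k\times Y\ \cong\ \bC^n\times T^*T^k\times Y
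\end{equation}
for every $Y$ of large dimension. Indeed, $m$ can be increased, so the left side is Liouville isomorphic to a flexible manifold by Proposition \ref{prop:crossing}. The right side is subcritical. Since $X$ is a ball, the underlying domains are diffeomorphic, with homotopic non-degenerate $2$-forms. So the uniqueness theorem applies.

(1)$\Rightarrow$(2). Here $V=X\times\bC^3$. Corollary \ref{cor:cones} says precisely that $\fc_X$ is $(1,m+3)$-displaceable from itself in $X$. Apply \eqref{eq:standard}.

(2)$\Rightarrow$(4). Take $Y$ to be the cotangent bundle of a torus. Every compact subset of $\bC^n\times T^*T^k$ is displaceable.

(4)$\Rightarrow$(3). The core is $(k,0)$-displaceable from itself. Apply \eqref{eq:standard} with $Y$ a cotangent bundle.

(3)$\Rightarrow$(1). Composing with translation by a closed $1$-form on $B$, we may assume that the symplectomorphism is exact. Use it to transport the product polarisation to $\bC^n\times T^*B$. The core of that manifold is subcritical, so its category vanishes by (M4), whatever the polarisation. By (M2) we have $\Sh(X\times T^*B;\bS)=0$, and by (M3) it follows that $\Sh(X;\bS)=0$.
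\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:framed}]
Given an embedding, vanishing follows from (M2)--(M4), as in the last paragraph.

Conversely, suppose that $\Sh(X;\bS)=0$. Take $m$ as in Corollary \ref{cor:cones}, and put $l=m+3$. Let $\gamma$ be a loop in the closed first quadrant of $\bC$, embedded apart from its corner at $0$, which leaves $0$ along the real axis and returns along the imaginary axis. Then
\[
S=\{\gamma(t)x\ :\ x\in S^{l-1}\}\subset\bC^l
\]
is a Whitney sphere. It is an exact Lagrangian immersion of $S^l$ with stably trivial Gauss map. Its only double point is the origin, and in a small ball $B$ about the origin it is $\bR^l\cup i\bR^l$. It gives an exact immersion of a neighbourhood of $\fc\times S^l\times S^1$, in $X\times T^*S^l\times T^*S^1$, into
\[
X\times\bC^3\times\bC^m\times T^*S^1\ \subset\ V\times\bC^m\times T^*S^1\ \cong\ \bC^{n+l}\times T^*S^1.
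\]
This immersion is compatible with the stable polarisations.

Corollary \ref{cor:cones} provides a compactly supported Hamiltonian isotopy $\psi_t$ of the target, which moves $\fc\times\bR^l\times S^1$ off $\fc\times i\bR^l\times S^1$. Conjugating by the Liouville flow, we can shrink its support into any neighbourhood of the core $\fc_V\times\{0\}\times S^1$. Since $S\cap(\bC^3\times\{0\})\subset\Xi$, Lemma \ref{lem:model}(2) shows that the compact set $\fc\times(S\setminus\operatorname{int}B)\times S^1$ misses this core. We may thus assume that it misses the support.

Apply $\psi_1$ to the sheet over $\bR^l\cap B$, and leave the rest of the immersion unchanged. The new immersion is exact, regularly homotopic to the old one, and injective on $\fc\times S^l\times S^1$. It is therefore an embedding on a neighbourhood of that set. Rescaling by the Liouville flows of source and target gives an embedding of $X_0\times D^*S^l\times D^*S^1$.
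\end{proof}

\end{document}
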